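\documentclass[a4paper,10pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\io}{\int_\Omega}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\Tm}{T_{\max}}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}

\title{Global solvability and blow-up in a parabolic-elliptic Keller--Segel system with singular sensitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
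\maketitle

\begin{abstract}
\noindent\textbf{Abstract:} We study the Neumann problem for
\[
u_t=\Delta u-\chi\nabla\cdot\Big(\frac uv\nabla v\Big),\qquad 0=\Delta v-v+u
\]
in an arbitrary smoothly bounded domain $\Omega\subset\R^n$, $n\ge3$. Global mass-conserving weak solutions are shown to exist for $\chi<\frac{n(n+2)}{(n-1)^2}$, beyond the range $\chi<\frac n{n-2}$ known for generalized solutions. We then prove that the threshold for global classical solvability is not $\frac n{n-2}$, but of the exact order $n^{-1/2}$: all solutions are global and bounded if $\chi\le\frac1{7\sqrt n}$, whereas for an absolute constant $K$ finite-time blow-up occurs whenever $\chi\ge\frac K{\sqrt n}$ and $\chi\ne\frac{n+2}{n-2}$. In low dimensions we obtain boundedness for $\chi\le\frac72$ if $n=3$ and for $\chi\le2$ if $n=4$.
\end{abstract}

\section{Introduction}

The movement of cells along the gradient of a chemical signal is commonly described by cross-diffusive systems going back to Keller and Segel (\cite{KS}). If the signal is produced by the cells, diffuses fast and is perceived according to the Weber--Fechner law, one arrives at
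\begin{equation}\label{KS}
\left\{\begin{array}{ll}
u_t=\Delta u-\chi\nabla\cdot(\frac uv\nabla v),&x\in\Omega,\ t>0,\\
0=\Delta v-v+u,&x\in\Omega,\ t>0,\\
\partial_\nu u=\partial_\nu v=0,&x\in\partial\Omega,\ t>0,\\
u(x,0)=u_0(x),&x\in\Omega.
\end{array}\right.
\end{equation}
Throughout, $\Omega\subset\R^n$ is a bounded domain with smooth boundary, $\chi>0$, and
\begin{equation}\label{IR}
u_0\in C^0(\bO),\qquad u_0\ge0,\qquad \io u_0>0.
\end{equation}
Positive multiples of solutions are again solutions. The basic question is therefore which values of $\chi$ exclude singularities.

For $n=2$ all of them do (\cite{FS16}), and we assume $n\ge3$ from now on. Nagai and Senba (\cite{NS}) proved that radial solutions are global if $\chi<\frac2{n-2}$ and may blow up if $\chi>\frac{2n}{n-2}$. (The first bound is quoted as $\frac n{n-2}$ in the preprint version of \cite{Black}; compare \cite{Le}.) Without symmetry, solutions are global and bounded for $\chi<\frac2n$ (\cite{Biler,FWY}). The best condition known to us is $\chi<\frac2n+\frac{2n-1}{2n^3}\sqrt{\frac n{2n+2}}$, due to Kurt (\cite{Kurt}), and the critical value is recorded as an open problem in \cite{Le}.

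Weaker solution concepts reach further. Adapting an approach of Lankeit and Winkler (\cite{LW}), Black (\cite{Black}) constructed global mass-conserving generalized solutions of \eqref{KS} for $\chi<\frac n{n-2}$. In that concept the first equation is replaced by an inequality for a power $u^p$ with $p<1$. Weak solutions, and their eventual smoothness for $n\in\{3,4\}$, were studied in \cite{AKL}. The number $\frac n{n-2}$ also appears in the fully parabolic system with fast cell diffusion, where Fujie and Senba (\cite{FS18}) proved boundedness below it and conjectured it to be critical. It is thus the natural candidate for the critical value in \eqref{KS}.

\medskip\noindent\textbf{Main results.}
Our first result extends the range of \cite[Theorem 1.1]{Black} in every dimension $n\ge3$, and it yields solutions in the usual weak sense.

\begin{theorem}\label{T1}
Let $n\ge3$ and $0<\chi<\frac{n(n+2)}{(n-1)^2}$. For each $u_0$ as in \eqref{IR} there is a global weak solution of \eqref{KS} in the sense of Definition \ref{weak}. It satisfies $u\in L^2_{loc}(\bO\times[0,\infty))$ and $\io u(\cdot,t)=\io u_0$ for a.e.\ $t>0$.
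\end{theorem}

The main question is whether solutions are in fact classical for all $\chi<\frac n{n-2}$. The next two theorems show that this is true for $n=3$ and $n=4$, and false for all large $n$.

\begin{theorem}\label{T2}
Let $n\ge3$ and $\chi>0$ satisfy one of the conditions
\[
\text{(i) } n=3,\ \chi\le\frac72;\qquad
\text{(ii) } n=4,\ \chi\le2;\qquad
\text{(iii) } \chi<\frac2n\cdot\frac{\sqrt{n+2}+1}{\sqrt{n+2}-1};\qquad
\text{(iv) } \chi\le\frac1{7\sqrt n}.
\]
Then for each $u_0$ as in \eqref{IR} the classical solution of \eqref{KS} is global and bounded.
\end{theorem}

\begin{theorem}\label{T3}
There is an absolute constant $K$ with the following property. Let $n\ge3$ and
\[
\chi>\frac{n+2}{n-2}\qquad\text{or}\qquad\frac K{\sqrt n}\le\chi<\frac{n+2}{n-2}.
\]
Then for every $\Omega$ and every $x_0\in\Omega$ there are a positive $u_0\in C^0(\bO)$, $T\in(0,\infty)$ and $k\in(2,n)$ such that the classical solution of \eqref{KS} exists on $(0,T)$ and $(T-t)^{k/2}u(x_0,t)$ has a positive limit as $t\nearrow T$.
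\end{theorem}

Condition (iii) improves on \cite{Kurt} in every dimension. Let $\chi_*(\Omega)$ be the infimum of all $\chi>0$ for which \eqref{KS} has an unbounded classical solution. Then Theorems \ref{T2} and \ref{T3} give
\[
\frac1{7\sqrt n}\le\chi_*(\Omega)\le\frac K{\sqrt n}\quad\text{for all }n\ge3,\qquad\qquad \frac72\le\chi_*(\Omega)\le5\quad\text{for }n=3.
\]
So $\frac n{n-2}$ is too small for $n=3$ and too large in high dimensions. We do not determine $\chi_*(\Omega)$ exactly, and $K$ comes from a compactness argument and is not explicit. Theorem \ref{T3} leaves out the value $\chi=\frac{n+2}{n-2}$, and we make no claim about the fully parabolic system.

Theorem \ref{T1} and parts (i)--(iii) of Theorem \ref{T2} rest on Bochner-type identities in the tradition of Gidas and Spruck (\cite{GS}). The number $\frac{n(n+2)}{(n-1)^2}$ is familiar from their parabolic use by Bidaut-V\'eron (\cite{BV}), and the reduction to a pointwise algebraic inequality is in the spirit of \cite{JM}. Part (iv) uses power weights and spherical harmonics, as in the work of Cordes (\cite{Cordes}). For Theorem \ref{T3} we find self-similar solutions in $\R^n$ by a shooting argument. We transfer them to $\Omega$ using that they have only finitely many unstable directions, an idea known from the semilinear heat equation and the classical Keller--Segel system (\cite{CRS,CZ}).

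\section{Solution concepts and basic properties}

\begin{definition}\label{weak}
A pair of functions $u,v\in L^1_{loc}([0,\infty);W^{1,1}(\Omega))$ with $u\ge0$, $v>0$ and $\frac uv\nabla v\in L^1_{loc}(\bO\times[0,\infty))$ is a global weak solution of \eqref{KS} if for all $\varphi\in C_0^\infty(\bO\times[0,\infty))$
\begin{gather*}
\int_0^\infty\!\!\io u\varphi_t+\io u_0\varphi(\cdot,0)=\int_0^\infty\!\!\io\Big(\nabla u-\chi\frac uv\nabla v\Big)\cdot\nabla\varphi,\\
\int_0^\infty\!\!\io(\nabla v\cdot\nabla\varphi+v\varphi)=\int_0^\infty\!\!\io u\varphi.
\end{gather*}
\end{definition}

As in \cite{Black}, we consider for $\eps\in[0,1)$ the equations
\begin{equation}\label{KSe}
u_{\eps t}=\Delta u_\eps-\chi\nabla\cdot\Big(\frac{u_\eps}{(1+\eps u_\eps)v_\eps}\nabla v_\eps\Big),\qquad0=\Delta v_\eps-v_\eps+u_\eps
\end{equation}
with the initial and boundary data of \eqref{KS}. The following facts are contained in \cite[Lemma 2.1, Proposition 3.1]{FWY} for $\eps=0$ and in \cite[Lemmas 3.1--3.3, 3.6]{Black} for $\eps>0$.

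\begin{lemma}\label{loc}
Let $\chi>0$, $\eps\in[0,1)$ and assume \eqref{IR}. Then \eqref{KSe} has a unique nonnegative classical solution on a maximal interval $(0,\Tm)$, with $u_\eps\in C^0(\bO\times[0,\Tm))\cap C^{2,1}(\bO\times(0,\Tm))$. If $\eps>0$, or if $u_\eps$ is bounded, then $\Tm=\infty$. Moreover, $\io u_\eps(\cdot,t)=\io u_0$ and $v_\eps\ge c_0$ with some $c_0>0$ independent of $\eps$ and $t$.
\end{lemma}

For $t>0$ the strong maximum principle and Schauder theory give $u_\eps>0$ in $\bO$ and $v_\eps(\cdot,t)\in C^3(\bO)$. When $\eps=0$ we drop the index, and we write $I_t:=(t,\min\{t+1,\Tm\})$.

We use the following standard facts. For $t\le1$ the Neumann heat semigroup satisfies Gaussian upper bounds and $\|e^{t\Delta}\nabla\cdot F\|_\infty\le Ct^{-1/2}\|F\|_\infty$. The Neumann Green function $\Gamma$ of $1-\Delta$ satisfies
\begin{equation}\label{green}
0\le\Gamma(x,y)\le C|x-y|^{2-n},\qquad|\nabla_x\Gamma(x,y)|\le C|x-y|^{1-n}.
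\end{equation}
By \cite[Lemma 4.2]{MS}, every $\varphi\in C^2(\bO)$ with $\partial_\nu\varphi=0$ satisfies
\begin{equation}\label{bdry}
\partial_\nu|\nabla\varphi|^2\le C(\Omega)|\nabla\varphi|^2\quad\text{on }\partial\Omega.
\end{equation}

Both of our boundedness proofs will end with the following criterion.

\begin{lemma}\label{morrey}
Suppose that $\int_{\Omega\cap B_r(x)}u(\cdot,t)\le Cr^{n-7/4}$ for all $x\in\bO$, $r>0$ and $t<\Tm$. Then $u$ is bounded and $\Tm=\infty$.
\end{lemma}

\begin{proof}
Let $T<\Tm$ and $M:=\max\{1,\sup_{t\le T}\|u(\cdot,t)\|_\infty\}$. Summing over dyadic annuli in \eqref{green} gives $|\nabla v|\le C(rM+r^{-3/4})$ for $t\le T$ and every $r>0$. Hence $|\nabla v|\le CM^{3/7}$. Likewise, the Gaussian bounds give $\|e^{\theta\Delta}u(\cdot,t)\|_\infty\le C\theta^{-7/8}$ for $\theta\le1$. Since $v\ge c_0$, Duhamel's formula on $((t-\frac1M)_+,t)$ shows that
\[
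M\le1+\|u_0\|_\infty+CM^{7/8}+CM^{-1/2}M^{10/7}.
\]
As $\frac{10}7-\frac12<1$, this bounds $M$ independently of $T$.
\end{proof}

\section{Global weak solutions}

The range in Theorem \ref{T1} comes from the following inequality.

\begin{lemma}\label{bochner}
For each $\eta>0$ there is $C>0$ such that all positive $\varphi\in C^3(\bO)$ with $\partial_\nu\varphi=0$ satisfy
\[
-\io\Delta\varphi\,\frac{|\nabla\varphi|^2}\varphi\le\Big(\frac{(n-1)^2}{n(n+2)}+\eta\Big)\io|\Delta\varphi|^2+C\io|\nabla\varphi|^2.
\]
\end{lemma}

\begin{proof}
Denote the left-hand side by $B$, and let $A:=\io|\Delta\varphi|^2$ and $Q:=\io\varphi^{-2}|\nabla\varphi|^4$. Integration by parts gives $2\io\varphi^{-1}D^2\varphi(\nabla\varphi,\nabla\varphi)=B+Q$. We apply $|S|^2\ge\frac1n(\operatorname{tr}S)^2$ to $S=D^2\varphi-\lambda\varphi^{-1}\nabla\varphi\otimes\nabla\varphi$ and integrate:
\[
\io|D^2\varphi|^2-\lambda(B+Q)+\lambda^2Q\ge\frac1n\big(A+2\lambda B+\lambda^2Q\big).
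\]
For $\lambda=\frac n{n-1}$ the terms containing $Q$ cancel, which leaves $\frac{n+2}{n-1}B\le\io|D^2\varphi|^2-\frac An$. By \eqref{bdry} and the trace inequality, for each $\eta'>0$ we have
\[
\io|D^2\varphi|^2=A+\frac12\int_{\partial\Omega}\partial_\nu|\nabla\varphi|^2\le A+\eta'\io|D^2\varphi|^2+C_{\eta'}\io|\nabla\varphi|^2.
\]
Taking $\eta'$ small proves the claim.
\end{proof}

\begin{lemma}\label{apriori}
Let $\chi<\frac{n(n+2)}{(n-1)^2}$ and $T>0$. Then there is $C(T)>0$ such that
\[
\int_0^T\!\!\io\Big(u_\eps^2+u_\eps\frac{|\nabla v_\eps|^2}{v_\eps}+\frac{|\nabla u_\eps|^2}{u_\eps}\Big)\le C(T)\qquad\text{for all }\eps\in(0,1).
\]
\end{lemma}

\begin{proof}
The second equation gives $\io|\Delta v_\eps|^2\le\io u_\eps^2$ and $\io|\nabla v_\eps|^2\le\io u_\eps v_\eps$. Since $u_\eps=-\Delta v_\eps+v_\eps$, Lemma \ref{bochner} provides $\delta>0$ such that
\[
\chi\io u_\eps\frac{|\nabla v_\eps|^2}{v_\eps}\le(1-\delta)\io u_\eps^2+C\io u_\eps v_\eps.
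\]
Because $(1-\Delta)^{-1}$ is symmetric,
\[
\frac12\ddt\io u_\eps v_\eps=\io u_{\eps t}v_\eps\le\io u_\eps(v_\eps-u_\eps)+\chi\io u_\eps\frac{|\nabla v_\eps|^2}{v_\eps}\le-\delta\io u_\eps^2+C\io u_\eps v_\eps.
\]
Gronwall's lemma now bounds the first two terms. The third is controlled through
\[
\ddt\io u_\eps\ln u_\eps+\frac12\io\frac{|\nabla u_\eps|^2}{u_\eps}\le\frac{\chi^2}{2c_0}\io u_\eps\frac{|\nabla v_\eps|^2}{v_\eps}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
By Lemma \ref{apriori}, H\"older's inequality and $v_\eps\ge c_0$, both $\nabla u_\eps$ and $\frac{u_\eps}{v_\eps}\nabla v_\eps$ are bounded in $L^{4/3}(\Omega\times(0,T))$. Hence $u_{\eps t}$ is bounded in $L^{4/3}((0,T);(W^{1,4}(\Omega))^*)$. The Aubin--Lions lemma and elliptic regularity yield $\eps=\eps_j\searrow0$ along which, for all $T$,
\[
u_\eps\to u\ \text{ and }\ \nabla u_\eps\rightharpoonup\nabla u\ \text{ in }L^{4/3}(\Omega\times(0,T)),\qquad v_\eps\to v\ \text{ in }L^{4/3}((0,T);W^{2,4/3}(\Omega)),
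\]
and $(u_\eps,v_\eps,\nabla v_\eps)\to(u,v,\nabla v)$ a.e. Then $v\ge c_0$, and $\frac{u_\eps\nabla v_\eps}{(1+\eps u_\eps)v_\eps}\to\frac uv\nabla v$ a.e.\ and weakly in $L^{4/3}$. We may thus pass to the limit in the weak form of \eqref{KSe} and in the mass identity. Fatou's lemma gives $u\in L^2_{loc}$.
\end{proof}

\begin{remark}
In \cite{Black} the hypothesis $\chi<\frac n{n-2}$ serves only to bound the same functions $u_\eps$ in $L^r(\Omega\times(0,T))$ for some $r>1$ (Lemma 4.3 there). Lemma \ref{apriori} gives this with $r=2$. Our solution is therefore also a generalized solution in the sense of that paper.
\end{remark}

\section{Global classical solutions}

In this section $\eps=0$, and we abbreviate
\[
h:=\ln v,\qquad w:=\frac uv,\qquad Y:=|\nabla h|^2,\qquad\text{so that}\qquad\Delta h=1-w-Y.
\]

\subsection{An estimate in $L^{n/2}(\Omega)$}

Let $p:=\frac n2$ and $\omega:=n-1+\frac1{n-1}$. We will add two divergences to the dissipation of $\io u^p$ so as to make it pointwise positive. For $\Phi(s)=a_0+a_1s+a_2s^p$ and $\Psi(s)=b_0+b_1s$, this leads to the function
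\begin{align*}
L(s,c,z):={}&s^{p-2}z^2-\chi_0s^{p-1}z+\Phi(s)\big((n+1)s+p+1-nc\big)+\Psi(s)\big(\omega c^2-ncs-pc\big)\\
&+\big(b_1c-\Phi'(s)\big)\big(z+s+2s^2-2sc\big),\qquad s>0,\ c,z\in\R.
\end{align*}

\begin{lemma}\label{alg}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $n=3$, $\chi_0=\frac72$ and $(a_0,a_1,a_2,b_0,b_1)=(10,4,\frac23,\frac{20}3,0)$;
\item[(b)] $n=4$, $\chi_0=2$ and $(a_0,a_1,a_2,b_0,b_1)=(2.14,\,2.5,\,1.1,\,2,\,1.2)$;
\item[(c)] $p\chi_0=1+\kappa$ with $0<\kappa<\frac2{\sqrt{n+2}-1}$, $a_1=b_1=0$, $a_2=\frac{\chi_0}p$, $b_0=\frac{4a_2\kappa^{p-1}}{n+1}$ and $a_0=\frac{1+\kappa}2b_0$.
\end{itemize}
Then $L\ge\delta\,(1+s^{p+1}+\Psi(s)c^2+s^{p-2}z^2)$ for some $\delta>0$.
\end{lemma}

\begin{proof}
In each case $L$ is a polynomial of degree two in $(c,z)$. Its quadratic part is comparable to $q:=\Psi c^2+s^{p-2}z^2$, and Young's inequality gives $L\ge\frac1Cq-C(1+s^{p+1})$. It therefore suffices to show that $L_0(s):=\min_{c,z}L\ge\delta(1+s^{p+1})$. All decimals below are exact.

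(a) With $x=\sqrt s$,
\[
L=\frac{z^2}x-\Big(\frac92x+4\Big)z+\frac{50}3c^2-(24x^2+40)c+\frac23x^5+8x^4+\frac23x^3+46x^2+25.
\]
Consequently,
\begin{align*}
L_0&=\tfrac23x^5-0.64x^4-\tfrac{211}{48}x^3+8.2x^2-4x+1\\
&\ge(1.2x^2-2.52x+0.7)^2+x^3\big(\tfrac23x^2-2.08x+1.65\big)+\big(0.1696x^2-0.472x+0.51\big).
\end{align*}
The last two quadratic polynomials have negative discriminants.

(b) Here
\begin{align*}
L={}&z^2-(4.2s+2.5-1.2c)z+\big(\tfrac{20}3+1.6s\big)c^2-(2.4s^2+14.2s+12.56)c\\
&+1.1s^3+8.6s^2+15.7s+6.42.
\end{align*}
Minimizing in $z$ gives $L\ge A_2c^2-A_1c+A_0$, where
\[
A_2=6.3+1.6s,\quad A_1=2.4s^2+11.68s+11.06,\quad A_0=1.1s^3+4.19s^2+10.45s+4.8575.
\]
The claim follows from
\[
4A_2A_0-A_1^2=1.28\,s(s-2.6)^2(s+4)+0.008s^3+0.9288s^2+1.4552s+0.0854.
\]

(c) Now
\[
L=s^{p-2}(z-\chi_0s)^2+a_2s^p(s-\kappa)+b_0\Big[\omega c^2-nc\Big(s+1+\frac\kappa2\Big)+\frac{1+\kappa}2\big((n+1)s+p+1\big)\Big].
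\]
Since $\omega\ge\frac{n^2}{n+1}$, the square bracket is at least $\frac{n+1}4(s(\kappa-s)+\delta_1)$ with $\delta_1:=\frac{1+\kappa}{n+1}-\frac{\kappa^2}4$. The restriction on $\kappa$ says that $\delta_1>0$, and we obtain
\[
L_0\ge a_2s(s-\kappa)(s^{p-1}-\kappa^{p-1})+a_2\kappa^{p-1}\delta_1.\qedhere
\]
\end{proof}

This algebraic fact yields a scale-invariant bound for the drift.

\begin{lemma}\label{drift}
Let $0<\chi\le\chi_0$ with $\chi_0$ as in Lemma \ref{alg}. Then $\sup_{t<\Tm}\int_{I_t}\io Y^{p+1}<\infty$.
\end{lemma}

\begin{proof}
Fix $t\in(0,\Tm)$. The matrix $H:=D^2h-\frac1n\mathrm{Id}$ has trace $-(w+Y)$. Recall that $b_1=0$ unless $p=2$, and put
\begin{gather*}
\Theta:=v^p(b_0Y^{p-1}+b_1w),\qquad\cD:=u^{p-2}|\nabla u|^2+v^p(w+Y)^{p+1}+\Theta|H|^2,\\
X_1:=v^p(a_0Y^p+a_1wY^{p-1}+a_2w^p)\nabla h,\qquad X_2:=\Theta\,(D^2h\nabla h-\Delta h\nabla h),\\
Z:=u^{p-2}|\nabla u|^2-\chi_0u^{p-1}\nabla u\cdot\nabla h-\nabla\cdot X_1+\nabla\cdot X_2.
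\end{gather*}
Both vector fields belong to $C^1(\bO)$. All errors will be bounded by multiples of
\[
R:=v^p(1+w+Y)^{p+\frac12}+(1+Y^{\frac12})\Theta|H|+b_1v(1+Y)|\nabla u|.
\]
Since $\Theta\le Cv^p(w+Y)^{p-1}$, Young's inequality gives
\begin{equation}\label{rem}
R\le\eta\cD+C_\eta v^p\qquad\text{for each }\eta>0.
\end{equation}

Consider a point where $Y>0$. We expand the divergences by means of
\[
\nabla Y=2D^2h\nabla h,\qquad\nabla w=\frac{\nabla u}v-w\nabla h,\qquad\nabla\cdot(D^2h\nabla h-\Delta h\nabla h)=|D^2h|^2-(\Delta h)^2,
\]
and then replace $D^2h$ by $H$ everywhere. This turns $Z$ into a quantity $\tilde Z$ with $|Z-\tilde Z|\le CR$. Let $s:=w/Y$. In an orthonormal basis whose first vector is $e:=Y^{-1/2}\nabla h$, write
\[
\nabla u=vY^{\frac32}(ze+\zeta),\qquad H=Y\begin{pmatrix}c-s-1&q^{T}\\q&S-\frac c{n-1}\mathrm{Id}\end{pmatrix},\qquad\zeta,q\perp e,\quad\operatorname{tr}S=0.
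\]
After the replacement we have
\begin{align*}
\nabla\ln(v^pY^j)&=Y^{\frac12}\big[(p+2j(c-s-1))e+2jq\big],\\
\nabla s&=Y^{\frac12}\big[(z+s+2s^2-2sc)e+\zeta-2sq\big],\\
H\nabla h-(\operatorname{tr}H)\nabla h&=Y^{\frac32}(ce+q),\\
|H|^2-(\operatorname{tr}H)^2&=Y^2\big[\tfrac n{n-1}c^2-2c(s+1)+2|q|^2+|S|^2\big].
\end{align*}
Since $X_1=v^pY^p\Phi(s)\nabla h$ and $\Theta=v^pY^{p-1}\Psi(s)$, it follows that
\[
\tilde Z=v^pY^{p+1}\Big\{L(s,c,z)+s^{p-2}|\zeta|^2+b_1\zeta\cdot q+(n\Psi-2b_1s)|q|^2+\Psi|S|^2\Big\}.
\]
In case (b) the terms containing $\zeta$ or $q$ read $|\zeta|^2+1.2\,\zeta\cdot q+(8+2.4s)|q|^2$. So in all cases Lemma \ref{alg} gives $\tilde Z\ge\delta\cD$ with some $\delta>0$.

Almost everywhere on $\{Y=0\}$ we have $D^2h=0$, hence $w=1$, $\nabla u=0$, $Z=0$ and $\cD\le Cv^p$. Thus $Z\ge\delta\cD-CR$ a.e.\ in $\Omega$.

On $\partial\Omega$ we have $X_1\cdot\nu=0$ and, by \eqref{bdry}, $X_2\cdot\nu=\frac12\Theta\,\partial_\nu Y\le C\Theta Y$. Moreover,
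\[
\int_{\partial\Omega}\Theta Y\le C\io\big(\Theta Y+|\nabla(\Theta Y)|\big)\le C\io R.
\]
Integrating $Z$ and using \eqref{rem} and $\chi\le\chi_0$, we find that
\[
\frac\delta2\io\cD-C\io v^p\le\io\big(u^{p-2}|\nabla u|^2-\chi_0u^{p-1}\nabla u\cdot\nabla h\big)\le-\frac{\chi_0}{\chi p(p-1)}\ddt\io u^p.
\]
The second equation, the Gagliardo--Nirenberg inequality and mass conservation give $\io v^p\le\io u^p\le\eta\io\cD+C_\eta$. Hence $\ddt\io u^p+\io u^p+\frac1C\io\cD\le C$. As $\cD\ge c_0^pY^{p+1}$, the claim follows.
\end{proof}

\begin{lemma}\label{low}
Under the assumptions of Lemma \ref{drift}, $u$ is bounded and $\Tm=\infty$.
\end{lemma}

\begin{proof}
Let $\varphi:=u^{n/2}$ and $y:=\io\varphi^2$. Testing with $u^{n-1}$ and using the inequalities of Young, H\"older and Sobolev, we obtain
\[
y'+\frac1C\io|\nabla\varphi|^2\le C\io\varphi^2Y\le C\|Y\|_{L^{p+1}}\|\varphi\|_{W^{1,2}}^{\frac{2n}{n+2}}\,y^{\frac2{n+2}}.
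\]
The Gagliardo--Nirenberg inequality and mass conservation give $y^{1+\theta}\le C\|\varphi\|_{W^{1,2}}^2$ for some $\theta>0$. Therefore $y'+c_1y^{1+\theta}\le a(t)y$ with $c_1>0$ and $a:=C(1+\io Y^{p+1})$, that is, $(y^{-\theta})'\ge c_1\theta-\theta ay^{-\theta}$. Since $\int_{I_t}a\le C$, integration over $((t-1)_+,t)$ bounds $y^{-\theta}$ from below. So $u$ is bounded in $L^n(\Omega)$, and Lemma \ref{morrey} applies by H\"older's inequality.
\end{proof}

\subsection{A weighted estimate in high dimensions}

Here $r:=|x|$. The gain in the dimension comes from the factor $\frac1{n-1}$ in the following one-sided Rellich inequality.

\begin{lemma}\label{rellich}
Let $\|\cdot\|$ be the norm of $L^2(\R^n;r^{-n-5/2}dx)$. If $V\in C_0^2(\R^n)$ is nonnegative and $V(0)>0$, then
\[
\|(-rV_r-V)_+\|\le\frac{11}{3(n-1)}\|r^2\Delta V\|.
\]
\end{lemma}

\begin{proof}
We may assume $V(0)=1$. Put $\tilde V:=V-1-x\cdot\nabla V(0)$ and
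\[
f:=(r\partial_r-1)\tilde V=rV_r-V+1.
\]
The functions $\tilde V$, $r\nabla\tilde V$ and $r^2D^2\tilde V$ are $O(\min\{r,r^2\})$, so their norms are finite. Using Plancherel's theorem in $\ln r$, we decompose $\tilde V$ into products of spherical harmonics of degree $j$ and powers $r^\lambda$ with $\operatorname{Re}\lambda=\frac54$. On these, $r\partial_r-1$ acts as $\lambda-1$, and $r^2\Delta$ acts as $(\lambda-j)(\lambda+j+n-2)$. For all integers $j\ge0$ we have $|\lambda-1|\le|\lambda-j|$ and $|\lambda+j+n-2|\ge n-1$. Hence $\|f\|\le\frac1{n-1}\|r^2\Delta V\|$.

Let $\phi:=(1-V)_+$, so that $0\le\phi\le1$. Where $\phi>0$ we have $r\phi_r=\phi-f$. Integrating $\partial_r(\phi^4r^{-5/2})$ along rays gives
\[
\frac32\|\phi^2\|^2=4\int\phi^3f\,r^{-n-5/2}\le4\|\phi^2\|\,\|f\|,
\]
so $\|\phi^2\|\le\frac83\|f\|$. Finally, $-rV_r-V=1-2V-f\le\phi^2+|f|$.
\end{proof}

\begin{lemma}\label{high}
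Let $n\ge196$ and $\chi\le\frac1{7\sqrt n}$. Then $u$ is bounded and $\Tm=\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: An unweighted estimate.} Let $R(t):=\|u(\cdot,t)\|^2_{W^{1,2}(\Omega)}$. Testing the second equation with $u^2/v$ gives $\io u^2(w+Y)=2\io u\nabla u\cdot\nabla h+\io u^2$. By Young's inequality,
\begin{equation}\label{unw}
\io u^2(w+Y)\le CR\qquad\text{and}\qquad\io u\nabla u\cdot\nabla h\le2\io|\nabla u|^2+\frac12\io u^2.
\end{equation}
Hence $\ddt\io u^2+2(1-2\chi)\io|\nabla u|^2\le\chi\io u^2$. Since $\chi<\frac12$, interpolation with the mass shows that $\int_{I_t}R\le C$.

\emph{Step 2: Localization.} Glue two copies of $\bO$ along $\partial\Omega$ using boundary normal coordinates. This gives a closed manifold with a Lipschitz metric. By the Neumann conditions, the even extensions of $u$ and $v$ are $C^2$ in space and solve the equations for that metric. We compose finitely many charts with affine maps. Then each $x_0\in\bO$ is the centre of a bi-Lipschitz chart $B_{\delta_0}(0)$ in which
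\[
mu_t=\nabla\cdot\big(A(\nabla u-\chi u\nabla h)\big),\qquad-\nabla\cdot(A\nabla v)=m(u-v),
\]
with $|m-1|+|A-\mathrm{Id}|\le Cr$ and $|\nabla A|\le C$. All constants are independent of $x_0$.

Let $\delta>0$ be small, and let $\zeta\in C_0^\infty(B_{2\delta};[0,1])$ equal $1$ on $B_\delta$. In the chart we put
\begin{gather*}
\gamma:=n-\tfrac72,\qquad\rho:=\zeta^2r^{-\gamma},\qquad\langle f\rangle:=\int\rho r^{-2}u^2f,\\
a:=-x\cdot\nabla\ln u,\qquad g:=-x\cdot\nabla h,\qquad\tau:=r^2w,\qquad N:=\langle1\rangle,\qquad J:=\langle g\rangle,\qquad W:=\langle\tau\rangle,\\
D:=\int\rho|\nabla u|^2\ge\langle a^2\rangle,\qquad P:=\int\rho u\nabla u\cdot\nabla h,\qquad Q:=\int\rho u^2|\nabla h|^2\ge\langle g^2\rangle.
\end{gather*}
These quantities are finite because $\gamma+2<n$. We write $\simeq$ and $\preceq$ for $=$ and $\le$ up to an additive error of at most $C\delta(D+N+Q)+C_\delta R$, with $C$ independent of $\delta$. This covers the terms coming from $m-1$ and $A-\mathrm{Id}$, the term $\int\rho u^2\le4\delta^2N$ and, by \eqref{unw}, the terms below that are supported in $\{r\ge\delta\}$.

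Testing the two equations with $\rho u$ and $\rho u^2/v$, respectively, we get
\begin{align}
\frac12\ddt\int m\rho u^2&\simeq-D-\gamma\langle a\rangle+\chi(P+\gamma J),\label{e1}\\
W+Q&\simeq2P+\gamma J.\label{e2}
\end{align}
Since $|P|\le\sqrt{DQ}$ and $|J|\le\sqrt{NQ}$, \eqref{e2} shows that $Q\le C(D+N)+C_\delta R$ for small $\delta$. So $Q$ can be dropped from the errors. Inserting $2P\le Q+D$ and $12P\le Q+36D$ into \eqref{e2} gives
\begin{equation}\label{e3}
W\preceq D+nJ_+\qquad\text{and}\qquad P\preceq3.6D+0.1\gamma J_+.
\end{equation}

\emph{Step 3: An estimate for $J$.} Let $\Lambda:=2n^{3/2}$, $\psi:=\min\{1,\tau/\Lambda\}$ and $\hat\psi:=\psi+\ln_+(\tau/\Lambda)$. Then
\[
x\cdot\nabla\hat\psi=\psi\,(2-a+g),\qquad(2\hat\psi+\psi)^2\le\frac{10\tau}\Lambda,\qquad1-\psi\le\frac\Lambda{4\tau},
\]
where we used $\max_{\xi\ge1}(3+2\ln\xi)^2/\xi=16/\sqrt e<10$. Integrating $\nabla\cdot(x\rho r^{-2}u^2f)$ with $f=1$ and $f=\hat\psi$ yields
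\begin{equation}\label{e4}
\langle a\rangle\simeq\tfrac34N
\end{equation}
and
\begin{equation}\label{e5}
\langle\psi g\rangle\simeq\big\langle(2\hat\psi+\psi)a-\tfrac32\hat\psi-2\psi\big\rangle\le\Big(\frac{10WD}\Lambda\Big)^{\frac12}\le\frac W{2n}+\frac{5D}{2\sqrt n}.
\end{equation}

For the remaining part of $J$, let $V:=\zeta v$ and let $|\cdot|_*$ be the norm of $L^2(r^{-\gamma-2}dx)$. The elliptic equation gives
\[
|\Delta V+\zeta u|\le C\big(\delta|D^2V|+|\nabla V|+V+\delta\zeta u\big)+C_\delta\mathbf 1_{\{\delta\le r\le2\delta\}}(|\nabla v|+v).
\]
By Hardy's inequality, $|V|_*+|\nabla V|_*\le C\delta|D^2V|_*$. The Riesz transforms are bounded on $L^2(r^{-b}dx)$ for $|b|<n$ (\cite{Stein}), so $|D^2V|_*\le C|\Delta V|_*$. For small $\delta$ it follows that
\[
\|r^2\Delta V\|=|\Delta V|_*\le(1+C\delta)\sqrt N+C_\delta\sqrt R.
\]
In $B_\delta$ we have $\rho r^{-2}u^2(g-1)_+^2\tau^{-2}=r^{-n-5/2}(-rV_r-V)_+^2$. Since $(1-\psi)g\le1+\frac\Lambda{4\tau}(g-1)_+$, the Cauchy--Schwarz inequality and Lemma \ref{rellich} give
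\[
\langle(1-\psi)g\rangle\preceq N+\frac\Lambda4\cdot\frac{11}{3(n-1)}N\le(1+2\sqrt n)N.
\]
We add \eqref{e5}, use \eqref{e3} and absorb $\frac12J_+$. The result is
\[
J_+\preceq(2+4\sqrt n)N+\Big(\frac5{\sqrt n}+\frac1n\Big)D.
\]

\emph{Step 4: Conclusion.} Since $\chi\sqrt n\le\frac17$ and $\chi\le\frac1{98}$, this and \eqref{e3} imply
\[
\chi(P+\gamma J)\preceq\chi(4.7+5.5\sqrt n)D+\chi(2.2+4.4\sqrt n)\gamma N\le0.9D+0.7\gamma N.
\]
By \eqref{e1} and \eqref{e4}, $\frac12\ddt\int m\rho u^2+0.1D+0.05\gamma N\preceq0$. Fixing $\delta$ small enough, we obtain $\ddt\int m\rho u^2+\int m\rho u^2\le CR$. By Step 1, $\int\rho u^2$ is bounded uniformly in $t$ and $x_0$. Hence $\int_{\Omega\cap B_\sigma(x_0)}u\le C\sigma^{(n+\gamma)/2}=C\sigma^{n-7/4}$ for small $\sigma$, and for all $\sigma$ by mass conservation. Lemma \ref{morrey} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
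Cases (i)--(iii) are Lemma \ref{low}. Case (iv) is Lemma \ref{high} if $n\ge196$. Otherwise $\frac1{7\sqrt n}<\frac2n$, and (iii) applies.
\end{proof}

\section{Construction of self-similar profiles}

Let $\cN:=(-\Delta)^{-1}$ be the Newtonian potential on $\R^n$. By a \emph{profile} we mean a smooth, positive, radial function $U$ on $\R^n$ such that, for some $k\in(2,n)$, $r^kU$ has a positive limit as $r\to\infty$ and
\begin{equation}\label{prof}
\frac k2U+\frac r2U_r=\Delta U-\chi\nabla\cdot\Big(\frac UV\nabla V\Big),\qquad V=\cN U.
\end{equation}
We write $d:=n-2$, $\alpha:=k-2\in(0,d)$, $\beta:=d-\alpha$ and $s:=\frac{r^2}2$. A prime denotes $-r\partial_r=-2s\partial_s$, the derivative with respect to the ``time'' $-\ln r$. We study the system
\begin{equation}\label{ode}
y'=(d-y)(2+y-\chi g)-s(y-\alpha),\qquad g'=g(y-g).
\end{equation}
Given a solution with $g>0$ and $\mu:=d-y>0$, define $V>0$ by $rV_r=-gV$, and put $M:=r^dgV$ and $U:=\mu gV/r^2$. Then $M=-r^{n-1}V_r$, and the second equation gives $rM_r=\mu M=r^nU$. Thus $-\Delta V=U$ for $r>0$. The first equation becomes
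\begin{equation}\label{UV}
r\partial_r\ln\frac U{V^\chi}=s\Big(1-\frac\beta\mu\Big),
\end{equation}
that is, $r^{n-1}(U_r-\chi UV_r/V)=\frac12(r^nU-\beta M)$. Differentiating this gives the differential equation in \eqref{prof} for $r>0$.

Above the Sobolev exponent there is an explicit solution. It is an analogue of the one in \cite{BCKSV} for the classical Keller--Segel system.

\begin{lemma}\label{explicit}
If $\chi>\frac{n+2}{n-2}$, then a profile exists.
\end{lemma}

\begin{proof}
Let $\alpha:=\frac4{\chi-1}\in(0,d)$, $b:=\frac{4\beta}k$ and $q:=\frac{r^2}{b+r^2}$. We have $q'=-2q(1-q)$, $s(1-q)=\frac b2q$ and $k-\chi\alpha=-2$. It follows that $y=kq-2$ and $g=\alpha q$ solve \eqref{ode}. They correspond to $V=(b+r^2)^{-\alpha/2}$ and $U=\alpha(n-kq)(b+r^2)^{-k/2}$.
\end{proof}

For smaller $\chi$ we shoot from infinity, with $\alpha$ as the parameter.

\begin{lemma}\label{shoot}
For each $\alpha\in(0,d)$ there is a solution of \eqref{ode} on a maximal interval $s\in(s_\alpha,\infty)$, $s_\alpha\ge0$, with $y,g=\alpha+O(1/s)$ as $s\to\infty$. It satisfies $y<d$, $0<g<d$ and
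\begin{equation}\label{gint}
\frac1{g(s)}=\int_s^\infty\exp\Big(-\int_s^\sigma\frac{y(\xi)}{2\xi}\,d\xi\Big)\frac{d\sigma}{2\sigma}.
\end{equation}
It depends continuously on $\alpha$, uniformly on closed half-lines in $(s_\alpha,\infty)$. The set $\mathcal A:=\{\alpha:s_\alpha>0\}$ is open, and $y\to-\infty$ as $s\searrow s_\alpha$ for $\alpha\in\mathcal A$.
\end{lemma}

\begin{proof}
Consider continuous $y$ on $[S,\infty)$ with $|y-\alpha|\le\frac12\min\{\alpha,\beta\}$. Formula \eqref{gint} defines a solution $g$ of the second equation. The value $g(s)$ lies between the infimum and the supremum of $y$ on $[s,\infty)$, and $y\mapsto g$ is Lipschitz in the supremum norm, uniformly in $S$. For large $S$, locally uniformly in $\alpha$, the equation
\begin{equation}\label{yint}
y(s)=\alpha+\int_s^\infty e^{\frac{s-\sigma}2}\big[(d-y)(2+y-\chi g)\big](\sigma)\frac{d\sigma}{2\sigma}
\end{equation}
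can therefore be solved by contraction. This gives the solution, its asymptotics and the continuous dependence.

At $y=d$ we would have $y'=-s\beta<0$. So $y<d$ persists, and then so does $0<g<d$. For bounded $s$ and sufficiently negative $y$ we have $y'\le-\frac12y^2$. Hence $\alpha\in\mathcal A$ if and only if $y$ becomes sufficiently negative somewhere. This is an open condition, and it forces $y\to-\infty$.
\end{proof}

A Pohozaev function shows that the upper end of $\mathcal A$ yields a profile.

\begin{lemma}\label{poho}
If $\chi<\frac{n+2}{n-2}$ and $\mathcal A\ne\emptyset$, then a profile exists.
\end{lemma}

\begin{proof}
Let $\theta:=\frac2{\chi+1}$, $\delta:=\frac12(\theta n-d)>0$ and $P:=g+\theta\mu-d$. From \eqref{ode} we compute
\begin{equation}\label{P}
rP_r=(g-\mu)P+2\delta\mu+\theta s(\mu-\beta).
\end{equation}
Since $g<d$, the inequality $P\ge\delta$ implies $\theta\mu>\delta$. At a point where $P=\delta$ we thus have $rP_r>\delta^2/\theta+s(\delta-\theta\beta)$. This is positive if $s\le s_*:=\delta^2/(\theta^2d)$, and for all $s$ if $\theta\beta<\delta$.

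For $\alpha\in\mathcal A$ we have $P\to+\infty$ as $s\searrow s_\alpha$. Hence $P>\delta$ for $s_\alpha<s\le s_*$. If $\theta\beta<\delta$, then $P>\delta$ for all $s>s_\alpha$, which contradicts $\mu\to\beta$ as $s\to\infty$. So $\alpha^*:=\sup\mathcal A<d$, and $\alpha^*\notin\mathcal A$ by openness. The solution for $\alpha^*$ exists for all $s>0$, and by continuous dependence it satisfies $P\ge\delta$ and $\mu\ge\delta/\theta$ on $(0,s_*]$.

By \eqref{UV}, $U/V^\chi$ has a positive limit as $r\to0$. By \eqref{P},
\[
r\partial_r(MVP)=MV\big(2\delta\mu+\theta s(\mu-\beta)\big)\ge0\qquad\text{for }s\le s_*.
\]
Thus $MV=-\frac12r^{n-1}(V^2)_r$ is bounded near $0$, and $V\le Cr^{-d/2}$ there. Since $V$ is decreasing in $r$ and $(\chi-1)\frac d2<2$, we get $\mu g=r^2U/V\le Cr^2V^{\chi-1}\le Cr^\kappa$ for some $\kappa>0$. Therefore $g=O(r^\kappa)$, and $V$ and $U$ have finite positive limits at $0$. This in turn gives $g=O(r^2)$ and, by \eqref{UV}, $U_r,V_r=O(r)$. So $U$ and $V$ are $C^1$ weak solutions across the origin, and they are smooth by elliptic regularity.

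By Lemma \ref{shoot}, $r^{\alpha^*}V$ and $r^kU$ have positive limits at infinity. Liouville's theorem gives $V=\cN U$.
\end{proof}

It remains to show that $\mathcal A\neq\emptyset$. The scale $n^{-1/2}$ arises here as the relative width of the shell $s=d+O(\sqrt d)$, in which the linear terms of the first equation in \eqref{ode} nearly cancel.

\begin{lemma}\label{nonempty}
There is an absolute constant $K$ such that $\mathcal A\ne\emptyset$ whenever $\frac K{\sqrt n}\le\chi\le5$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of pairs $(n,\chi)$ with $d\to\infty$ and $\chi\sqrt d\to\infty$ for which $s_\alpha=0$ for all $\alpha$. We consider sufficiently late members of this sequence, and put $G:=\chi g$, $s_1:=d-6\sqrt d$ and $s_2:=d-12\sqrt d$.

\emph{Step 1: If $G\le1$ on a half-line $[\bar s,\infty)$, then $\alpha<g<y$, $y'>0$ and $g'>0$ there.}
By \eqref{yint}, $y>\alpha$ for large $s$. This persists because $y'>0$ wherever $y=\alpha$. At a zero of $y'$ we have
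\[
y''=-(d-y)G'+2s(y-\alpha)=(d-y)\big[2(2+y-G)-G(y-g)\big]>0.
\]
Since $y\to\alpha$ from above as $s\to\infty$, we have $y'>0$ at arbitrarily early times, and hence throughout. Now \eqref{gint} gives $\alpha<g<y$, and so $g'>0$.

\emph{Step 2: There is $\alpha\in(0,4)$ such that $G\le1$ on $[s_1,\infty)$ and $G(s_1)=1$.}
On a half-line as in Step 1, $y'>0$ implies $s(y-\alpha)\le d(d+2)$. Thus $(\ln g)'\le d(d+2)/s$ and $g\le\alpha\exp(\frac{d(d+2)}{2s})$. By a continuity argument, $\sup_{s\ge s_1}G<1$ for small $\alpha$.

Now let $\alpha=4$ and suppose that $G\le1$ on $[s_1,\infty)$. There, $y'\ge(d-s)y-y^2+4s$. The function $\underline y:=\frac{4s}{s-s_2}$ satisfies $\underline y\le\sqrt d$, and therefore
\[
\underline y'\le\tfrac12\underline y^2\le12\sqrt d\,\underline y-\underline y^2=(d-s)\underline y-\underline y^2+4s.
\]
Hence $(\underline y-y)'\le(d-s-y-\underline y)(\underline y-y)$. If $\underline y-y$ were positive at some time, it would be positive at all earlier times and decreasing in time for $s\ge d$. This is impossible, because it tends to $0$ as $s\to\infty$. So $y\ge\underline y$, and \eqref{gint} yields
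\[
\frac1{g(s_1)}\le\int_{s_1}^\infty\Big(\frac{s_1-s_2}{\sigma-s_2}\Big)^2\frac{d\sigma}{2s_1}=\frac{3\sqrt d}{s_1}.
\]
Then $G(s_1)\ge\frac{\chi s_1}{3\sqrt d}>1$, a contradiction. By continuity, $\sup_{s\ge s_1}G=1$ for some $\alpha\in(0,4)$, and by Step 1 the supremum is attained at $s_1$.

\emph{Step 3: The limit problem.} With this $\alpha$, put $Y:=y/\sqrt d$ and $s=d\,e^{-2T/\sqrt d}$. Then
\[
Y_T=\Big(1-\frac Y{\sqrt d}\Big)(2-G)+\frac{\alpha s}d+\frac{d-s}{\sqrt d}Y-Y^2,\qquad G_T=G\Big(Y-\frac G{\chi\sqrt d}\Big).
\]
The value of $T$ corresponding to $s_1$ tends to $3$. For $s_1\le s\le d$, the inequality $y'>0$ gives $y^2\le(d-s)y+6d$, so $(Y,G)$ is uniformly bounded there. Along a subsequence, $\alpha+2\to k_0\in[2,6]$, and $(Y,G)$ converges to a maximal solution of
\[
Y_T=k_0-G+2TY-Y^2,\qquad G_T=GY,
\]
locally uniformly on its interval of existence $[0,T_\infty)$, where $T_\infty>3$. The limit has $G(3)=1$, so $G>0$ throughout. On $[0,3]$ it satisfies $Y\ge0$ and $Y_T\ge1+2TY-Y^2$. Comparison with the subsolution $T\mapsto T$ gives $Y(3)\ge3$.

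\emph{Step 4: The limit satisfies $Y<-3$ at some time $T>3$.} Suppose not. Since $Y_T\le k_0+T^2$, we then have $T_\infty=\infty$. Moreover,
\[
G_{TT}=2TG_T+k_0G-G^2.
\]
With $\Pi(G):=\frac13G^3-\frac{k_0}2G^2$, the energy $E:=\frac12G_T^2+\Pi(G)$ is nondecreasing, and $E(3)\ge\frac92-3>0$.

At any zero of $G_T$ in $(3,\infty)$ we thus have $G>\frac32k_0$ and $G_{TT}<0$. If there is such a zero $T_0$, then $G$ is strictly decreasing afterwards. Then $\frac12G_T^2\ge\Pi(G(T_0))-\Pi(G)$ is bounded away from zero for $T\ge T_0+1$, which contradicts $G>0$.

So $G_T>0$ on $[3,\infty)$. As long as $G\le\frac32k_0$ we have $G_T^2\ge2E(3)$. Hence eventually $G\ge\frac32k_0$, and then $(e^{-T^2}G_T)_T\le-\frac13e^{-T^2}G^2$. Integration over $(T,T+\frac1T)$ gives $G_T\ge\frac{G^2}{3e^3T}$ for large $T$. Thus $1/G$ becomes negative, which is again absurd.

\emph{Step 5.} For late members of the sequence, Step 4 gives $y<-3\sqrt d$ at some $s<d-2$. From then on,
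\[
y'\le2d+\alpha s+(d-s-2)y-y^2\le6d-y^2.
\]
So $y\to-\infty$ in finite time, contradicting $s_\alpha=0$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Under the assumptions of Theorem \ref{T3}, Lemmas \ref{explicit}--\ref{nonempty} provide a profile $U$. We take $x_0=0$ and place the blow-up time at $t=0$. For $t<0$ let
\[
\bar u:=(-t)^{-\frac k2}U\Big(\frac x{\sqrt{-t}}\Big),\qquad\bar v:=\cN\bar u,\qquad\bar F:=-\chi\frac{\bar u}{\bar v}\nabla\bar v,\qquad\ell:=(|x|^2-t)^{\frac12}.
\]
Then $\bar u_t=\Delta\bar u+\nabla\cdot\bar F$ in $\R^n$. The functions $\ell^k\bar u$ and $\ell^{k-2}\bar v$ lie between two positive constants, and $|\nabla\bar v|\le C\ell^{1-k}$. The linearization of the flux is
\[
\cB\phi:=-\chi\Big(\phi\frac{\nabla\bar v}{\bar v}+\bar u\nabla\frac{\cN\phi}{\bar v}\Big).
\]
We will use the elementary estimate
\begin{equation}\label{pot}
\int_{\R^n}|x-y|^{j-n}\ell(y,t)^{-m}\,dy\le C\ell(x,t)^{j-m},\qquad j\in\{1,2\},\quad2<m<n.
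\end{equation}
It shows that $|\phi|\le\ell^{-m}$ implies $|\cB\phi|\le C\ell^{-m-1}$ for these $m$. We fix $\eta\in(0,1)$ with $k-2\eta>2$ and put $\varpi:=\ell^{-k+\eta}+\ell^{-k+2\eta}$.

In the following lemma the initial value is chosen so as to suppress the unstable modes.

\begin{lemma}\label{linear}
There is $C>0$ such that the following holds for all $\eps\in(0,1)$ and $t_0:=-\eps^2$. There is a linear map which assigns to each measurable vector field $E$ with $|E|\le A\ell^{-k-1+2\eta}$ a continuous mild solution of
\[
\phi_t=\Delta\phi+\nabla\cdot(\cB\phi+E)\qquad\text{in }\R^n\times[t_0,0)
\]
satisfying $|\phi|\le CA\eps^{\eta/2}\varpi$.
\end{lemma}

\begin{proof}
Let $A=1$. We set $\lambda=\sqrt{-t}=\eps e^{-\sigma/2}$, $\xi=x/\lambda$, $\tilde\phi=\lambda^k\phi$ and $\tilde E=\lambda^{k+1}E$. Let $\|f\|_m:=\sup(1+|\xi|^2)^{m/2}|f|$, and let $X_m$ be the corresponding space of continuous functions. Note that $\|\tilde\phi\|_{k-a}\le\lambda^a$ is equivalent to $|\phi|\le\ell^{-k+a}$, and that $\|\tilde E\|_{k+1-2\eta}\le\lambda^{2\eta}$. The equation becomes
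\begin{equation}\label{duh}
\tilde\phi(\sigma)=S(\sigma)\tilde\phi(0)+\int_0^\sigma S(\sigma-\sigma')\nabla\cdot(B\tilde\phi+\tilde E)(\sigma')\,d\sigma',\qquad\sigma\ge0,
\end{equation}
where $B$ is $\cB$ at $t=-1$ and $S(\sigma)f(\xi):=e^{-k\sigma/2}\big(e^{(1-e^{-\sigma})\Delta}f\big)(e^{-\sigma/2}\xi)$. From this formula, for all $m\ge0$,
\begin{equation}\label{S}
\|S(\sigma)f\|_m\le Ce^{-\frac{k-m}2\sigma}\|f\|_m,\qquad\|S(\sigma)\nabla\cdot f\|_m\le C(1+\sigma^{-\frac12})e^{-\frac{k-m}2\sigma}\|f\|_m.
\end{equation}

Take $m:=k-\frac32\eta$. Since $\|Bf\|_{m+1}\le C\|f\|_m$, equation \eqref{duh} is uniquely solvable for each initial value in $X_m$. Let $\cM:X_m\to X_m$ be its time-one map for $\tilde E=0$. The operator $\cM-S(1)$ maps bounded sets of $X_m$ to sets bounded in $X_{m+1}\cap C^{1/2}(\R^n)$, so it is compact. By \eqref{S}, the essential spectral radius of $\cM$ is at most $e^{-3\eta/4}$.

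We can thus choose $\eta_1\in(\eta,\frac32\eta)$ such that $\cM$ has no spectrum on the circle of radius $q:=e^{-\eta_1/2}$. Let $P_s$ and $P_u$ be the spectral projections for its interior and its exterior. Then $\|\cM^jP_s\|\le Cq^j$ and $\|\cM^{-j}P_u\|\le Cq^{-j}$ for $j\ge0$.

Let $f_i$ be the value at time $i+1$ of the solution with forcing $\tilde E$ that starts from zero at time $i$. Then $\|f_i\|_m\le C\eps^{2\eta}e^{-\eta i}$, and $e^{-\eta}<q$. Therefore
\[
\tilde\phi_j:=\sum_{0\le i<j}\cM^{j-1-i}P_sf_i-\sum_{i\ge j}\cM^{j-1-i}P_uf_i
\]
satisfies $\tilde\phi_{j+1}=\cM\tilde\phi_j+f_j$ and $\|\tilde\phi_j\|_m\le C\eps^{2\eta}q^j$. So the solution of \eqref{duh} with initial value $\tilde\phi_0$ obeys $\|\tilde\phi(\sigma)\|_m\le C\eps^{2\eta}e^{-\eta_1\sigma/2}$. Consequently,
\[
\|(B\tilde\phi+\tilde E)(\sigma)\|_{k-\eta}\le C\eps^{2\eta}e^{-\eta_1\sigma/2}.
\]
By \eqref{S}, the first term on the right of \eqref{duh} is now bounded by $C\eps^{\eta/2}\lambda^{3\eta/2}$ in $X_m$, and the second by $C\eps^\eta\lambda^\eta$ in $X_{k-\eta}$. Hence $|\phi|\le C\eps^{\eta/2}\ell^{-k+3\eta/2}+C\eps^\eta\ell^{-k+\eta}\le C\eps^{\eta/2}\varpi$.
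\end{proof}

The nonlinear remainder, the term $-v$ and the boundary can now be treated as perturbations.

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
Fix $\zeta\in C_0^\infty(\Omega)$ with $\zeta=1$ near $0$. Let $\mathcal S$ be the complete metric space of pairs $\phi\in C^0(\R^n\times[t_0,0))$, $\psi\in C^0(\bO\times[t_0,0))$ with
\[
\|(\phi,\psi)\|:=\max\big\{\sup|\phi|/\varpi,\ \sup|\psi|\big\}\le\delta.
\]
For such a pair put $z:=\bar u+\phi$ in $\R^n$ and $u:=z+\psi$ in $\bO$, and let $v$ solve $-\Delta v+v=u$ with $\partial_\nu v=0$. Since $\ell$ is bounded on $\Omega\times[-1,0)$, we can fix $\delta>0$ such that always $\frac12\bar u\le u\le2\bar u$. Neither $\delta$ nor the constants below depend on $\eps$.

\emph{Step 1: The error in the flux.} The function $v-\zeta\cN z$ has vanishing normal derivative, and
\[
(1-\Delta)(v-\zeta\cN z)=\psi+(1-\zeta)z-\zeta\cN z+2\nabla\zeta\cdot\nabla\cN z+\Delta\zeta\,\cN z=O(\ell^{-k+2\eta}).
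\]
By \eqref{green} and \eqref{pot}, in $\Omega$ we have
\[
|v-\cN z|+\ell|\nabla(v-\cN z)|\le C\ell^{2-k+2\eta},\qquad|\cN\phi|+\ell|\nabla\cN\phi|\le C\ell^{2-k+\eta}.
\]
In particular, $v\ge\frac1C\ell^{2-k}$ where $\ell$ is small. Elsewhere the same bound follows from $v\ge\min u\ge\frac1C$. Write
\[
(\ell^ku,\ell^{k-2}v,\ell^{k-1}\nabla v)=\Xi_0+\Xi_1+\Xi_2,
\]
where $\Xi_0$ and $\Xi_1$ are the corresponding triples for $(\bar u,\bar v)$ and $(\phi,\cN\phi)$. Then $\Xi_1=O(\ell^\eta)$ and $\Xi_2=O(\ell^{2\eta})$. Both are affine in $(\phi,\psi)$, and the same estimates show that their Lipschitz constants have these orders too. Define
\[
E:=-\chi\mathbf 1_\Omega\frac uv\nabla v-\bar F-\cB\phi.
\]
With $f(a,b,c):=-\chi ac/b$, in $\Omega$ we have
\[
E=\ell^{-k-1}\big[f(\Xi_0+\Xi_1+\Xi_2)-f(\Xi_0)-Df(\Xi_0)\Xi_1\big].
\]
The arguments stay in a fixed compact convex subset of $\{b>0\}$. Outside $\Omega$, $\ell$ is bounded from below. Taylor's formula and \eqref{pot} therefore show that, in all of $\R^n$ and for any two pairs in $\mathcal S$,
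\begin{equation}\label{Eest}
|E|\le C\ell^{-k-1+2\eta},\qquad|E_1-E_2|\le C\|(\phi_1-\phi_2,\psi_1-\psi_2)\|\,\ell^{-k-1+2\eta}.
\end{equation}

\emph{Step 2: The fixed point map.} Let $\phi^*$ be the function assigned to $E$ by Lemma \ref{linear}. Put $z^*:=\bar u+\phi^*$ and $F^*:=\bar F+\cB\phi^*+E$, so that $z^*_t=\Delta z^*+\nabla\cdot F^*$ in $\R^n$. Let $u^*$ be the mild solution of the same equation in $\Omega$ under no-flux conditions with $u^*(t_0)=z^*(t_0)$, and set $\psi^*:=u^*-z^*$. Applying Duhamel's formula for the Neumann semigroup to $u^*-\zeta z^*$ gives
\begin{align*}
\psi^*(t)={}&e^{(t-t_0)\Delta}\big[(1-\zeta)z^*(t_0)\big]-(1-\zeta)z^*(t)\\
&+\int_{t_0}^te^{(t-t')\Delta}\Big[\nabla\cdot\big((1-\zeta)F^*+2z^*\nabla\zeta\big)+F^*\cdot\nabla\zeta-z^*\Delta\zeta\Big]dt'.
\end{align*}
All data here are supported away from the origin, where $z^*$ and $F^*$ are bounded. So the integral is $O(\eps)$, and $\phi^*$ contributes $O(\eps^{\eta/2})$ to the first line. By \eqref{Eest} and linearity, the Lipschitz constants of these terms with respect to $(\phi,\psi)$ have the same orders.

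The contribution of $\bar u$ to the first line does not depend on $(\phi,\psi)$. Since $r^kU$ converges at infinity, $(1-\zeta)\bar u$ extends continuously to $\bO\times[-1,0]$. Hence this contribution tends to zero uniformly as $\eps\to0$. For small $\eps$, the map $(\phi,\psi)\mapsto(\phi^*,\psi^*)$ is thus a contraction of $\mathcal S$ into itself.

\emph{Step 3: Conclusion.} At the fixed point we have $F^*=-\chi\frac uv\nabla v$ in $\Omega$ and $u^*=u$. So $u$ is a positive continuous mild solution of \eqref{KS} on $[t_0,0)$. By the usual Gronwall argument, it coincides with the classical solution from Lemma \ref{loc} with initial value $u(\cdot,t_0)$. Finally,
\[
(-t)^{\frac k2}u(0,t)=U(0)+O\big((-t)^{\frac\eta2}\big)\qquad\text{as }t\nearrow0.
\]
Shifting time by $T:=\eps^2$ completes the proof.
\end{proof}

\end{document}
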